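\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\Fp}{\mathbb F_p}
\newcommand{\DD}{\mathbb D}\newcommand{\KK}{\mathcal K}\newcommand{\LL}{\mathcal L}
\newcommand{\cD}{\mathcal D}\newcommand{\cC}{\mathcal C}\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}\newcommand{\cO}{\mathcal O}
\newcommand{\NN}{\mathbf N}\newcommand{\dd}{\mathbf d}\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\ct}{\mathrm{ct}}\newcommand{\dR}{\mathrm{dR}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\begin{document}

\title[Local $\epsilon$-isomorphisms and perfect residue fields]{On local $\epsilon$-isomorphisms over $p$-adic fields with arbitrary perfect residue field}
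\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local $\epsilon$-isomorphisms of Kato and Venjakob trivialise the determinant of Galois cohomology, and so they presuppose a finite residue field. We construct $\epsilon$-isomorphisms for families of any rank over any complete discretely valued field of mixed characteristic $(0,p)$ with perfect residue field $k$, and we prove their descent formula for all de Rham representations. Galois cohomology is replaced by its Dieudonn\'e module, a perfect complex over a skew Laurent ring. For infinite $k$ the local constants become isocrystals of rank one. We construct these geometric $\epsilon$-factors and characterise them by specialisation to the constants of Deligne and Langlands.
\end{abstract}
\maketitle

\section{Introduction}

Local constants enter Iwasawa theory through the $\epsilon$-isomorphisms conjectured by Kato \cite{Ka2} and by Fukaya and Kato \cite[\S3]{FK}. For a family $T$ of $p$-adic representations of $G_{\Q_p}$, such an isomorphism identifies the inverse determinant of $R\Gamma(\Q_p,T)$ with a twist of $\det T$. It should commute with specialisation. At de Rham points it should be given by the Bloch--Kato maps together with $\Gamma$-factors, Euler factors and $\epsilon$-factors. For $T$ of rank one this is the main theorem of Venjakob \cite[\S2]{Ve}, which completes an argument of Kato.

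The conjecture is also known for abelian deformations of crystalline representations \cite{BB,LVZ,BV}, for trianguline families \cite{Na2} and in rank two \cite{Na3,RJ}. Ishida and Nakamura \cite{IN} reduce the case of a cyclotomic de Rham deformation to the associated $p$-adic differential equation, and \cite{MSVW} treats a Lubin--Tate variant in rank one. All these results, like the conjecture itself, need a finite residue field. The natural setting of $p$-adic Hodge theory is a \emph{perfect} residue field $k$, but there $H^1$ is no longer finitely generated. For $\ell$-adic coefficients with $\ell\neq p$, local constants over such $k$ have been constructed as characters of $G_k$ by Yasuda \cite{Ya} and, in equal characteristic, by Guignard \cite{Gu}.

The aim of this article is to extend the theorem of \cite{Ve} to every perfect $k$, in every rank and for every $p$. Put $K=W(k)[1/p]$; finite extensions of $K$ are covered by induction of representations. As in \cite{Beg}, we let the residue field vary and view Galois cohomology as a group over $k$. We represent it by a perfect complex $\RG(K,T)$ over a completed skew Laurent ring $\DD=(W(k)\hot\Lambda)\langle F^{\pm1}\rangle$, where $\Lambda$ is the coefficient ring of $T$. The main result, Theorem \ref{main}, provides isomorphisms
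\[
\epsilon_\Lambda(T):\ \dd_{\DD}(\RG(K,T))^{-1}\longrightarrow \DD\otimes\LL(T),
\]
where the line $\LL(T)$ depends only on $\det T$. They are multiplicative and compatible with change of $\Lambda$ and of $k$. For \emph{every} de Rham representation $V$ they satisfy
\[
\epsilon_L(V)=\Gamma(V)\cdot\frac{[1-\varphi]}{[1-p^{-1}\varphi^{-1}]}\cdot\epsilon_{\dR}(D_{\mathrm{pst}}(V))\circ\theta(V).
\]

For infinite $k$ a determinant over $\DD[1/p]$ amounts to an integer and an isocrystal of rank one (Lemma \ref{K1}). The integer in $\epsilon_{\dR}$ is minus the conductor, and the isocrystal is a geometric $\epsilon$-factor. Its existence and characterisation form our second result, Theorem \ref{geom}. For $k=\Fp$ the variable $F$ parametrises unramified twists, and in rank one the specialisation $F=1$ is the isomorphism of \cite{Ve}. The descent formula for $k=\Fp$ in arbitrary rank is an input for the infinite case. As we know no reference for it, we prove it in Section \ref{finite}.

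As in \cite{Ve}, the construction starts from the Coleman map $1-\varphi$. Nakamura \cite{Na3} proposed to use it in higher rank on the boundary of weight space. There we trivialise Iwasawa cohomology by explicit bases and extend it to a projective line. We then move the trivialisation from $\infty$ to the trivial character. This device, akin to the determinant lines of \cite{BBE}, works over non-commutative rings. The descent formula is reduced to the differential equation, an idea taken from \cite{IN}. It is then specialised to finite fields, and finally derived from Kato's explicit reciprocity law \cite{Ka1} and $p$-adic Fourier theory \cite{ST}.

Our rings $\Lambda$ are commutative. We do not extend the duality relation of \cite{Ve}, and we do not claim that $\epsilon_\Lambda(T)$ is determined by its listed properties.

\section{$\epsilon$-isomorphisms for representations of any rank}

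Let $k$ be a perfect field of characteristic $p$ and let $\sigma$ be the Frobenius of $K=W(k)[1/p]$. Every complete discretely valued field of mixed characteristic with perfect residue field is finite over such a $K$ with $k$ infinite or $k=\Fp$. It therefore suffices to state the descent formula in these two cases.

Let $\kappa$ be the cyclotomic character and write $\Gamma=G(K(\mu_{p^\infty})/K)=\Delta\times\gamma^{\Z_p}$. Here $\Delta$ is finite and $\kappa(\gamma)=\exp(p^{n_0})$, with $n_0=1$ for odd $p$ and $n_0=2$ for $p=2$. Put $\gamma_n=\gamma^{p^{n-n_0}}$. We fix a basis $\zeta$ of $\Z_p(1)$ and set $t=\log[\zeta]$ and $X=[\zeta]^{-1}-1$. The inverse reflects the use of $-\epsilon$ in \cite{Ve}.

Let $\Lambda$ be a finite product of complete noetherian local commutative rings with finite residue fields of characteristic $p$. Let $T$ be a free $\Lambda$-module of rank $d$ with continuous $G_K$-action. For finite $\Lambda$ we put
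\[
S=W(k)\otimes\Lambda,\qquad \DD=\DD_\Lambda=S[F^{\pm1}],\qquad Fs=\sigma(s)F .
\]
For general $\Lambda$, all rings, complexes and isomorphisms are defined as limits over the finite quotients. So we assume until the end of \S\ref{twisting} that $\Lambda$ is finite. Determinants are discussed in Appendix \ref{appB}.

\subsection{Galois cohomology}\label{cohom}

Write $A=\DD$; this ring is noetherian. Fontaine's $(\varphi,\Gamma)$-module $D=D(T)$ is free of rank $d$ over $S((X))$. Let $\varphi$ and $\Gamma$ act $A$-linearly on $A((X))$ and put
\begin{equation}\label{lin}
\cD=A((X))\otimes_{S((X))}D,\qquad \varphi(a\otimes x)=\varphi(a)F^{-1}\otimes\varphi(x).
\end{equation}
Then $\varphi$, its usual left inverse $\psi$, and $\Gamma$ are $A$-linear on $\cD$. Let $H(\cD)$ be the Herr complex, that is, the Koszul complex of $\varphi-1$ and $\gamma-1$ on $\cD^\Delta$. We define
\[
\RG(K,T):=H(\cD).
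\]
Put $Y=\gamma-1$ and $\cP=(\cD^{\psi=0})^\Delta$. For a basis $e$ of $\cD$ set
\[
\beta_n(e)=\sum_{\delta\in\Delta}\delta\bigl((1+X)\varphi^n(e)\bigr)\in\cP^d .
\]
The following estimate is a variant of a standard one, cf.\ \cite{Col} and \cite[Thm.~3.1.1]{KPX}.

\begin{lem}\label{basis}
For $n\gg0$ the family $\beta_n(e)$ defines a topological isomorphism $A((Y))^d\cong\cP$. For $P\in GL_d(A((X)))$ we have
\[
\beta_n(Pe)=P_n(\gamma_n-1)\,\beta_n(e)\qquad\text{with }P_n\to P\text{ as }n\to\infty .
\]
\end{lem}

\begin{proof}
Give $\cD$ the $X$-adic norm defined by $e$. On $(1+X)\varphi^n(\cD)\cong\cD$ the element $\gamma_n$ acts as $(1+X)^{a_n}\gamma_n$, where $a_n=(\exp(p^n)-1)/p^n$ tends to $1$. Hence $Z=\gamma_n-1$ acts as $X+u_n$ with $\|u_n\|\to0$. By the ultrametric inequality, $Z^i=X^i(1+u_{n,i})$ with $\|u_{n,i}\|\le\|u_n\|/|X|$ for all $i\in\Z$. So the map $(f_j)\mapsto\sum f_j(Z)e_j$ tends in operator norm to $(f_j)\mapsto\sum f_j(X)e_j$. It is thus bijective for large $n$, and the coordinates $P_n$ of $Pe$ tend to $P$. Finally, $\cD^{\psi=0}$ is the sum of the $(1+X)^i\varphi^n(\cD)$ for $i\in(\Z/p^n)^\times$, so it is induced from the summand with $i=1$.
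\end{proof}

\begin{prop}\label{perfect}
\begin{enumerate}
\item The complex $\cC=[\cD^\Delta\xrightarrow{\psi-1}\cD^\Delta]$, in degrees $1$ and $2$, is perfect over $A[[Y]]$. Its derived fibre at $Y=0$ is $H(\cD)$. The map $1-\varphi\psi$ induces $\cC[1/Y]\cong\cP[-1]$.
\item Let $k'/k$ be a perfect extension and $K'=W(k')[1/p]$. Then
\[
\DD'\otimes^{\mathbb L}_{\DD}\RG(K,T)\cong\RG(K',T),\qquad (W(k')\otimes\Lambda)\otimes^{\mathbb L}_{\DD}\RG(K,T)\cong R\Gamma(K',T).
\]
Here $\DD'$ is the ring attached to $k'$, and $F^{-1}$ acts on $W(k')$ by $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cD_i=\cD^\Delta\cap X^iA[[X]]e$. There is $c$ with $\varphi(\cD_i)\subset\cD_{i+1}$ and $\psi(\cD_{-i})\subset\cD_{1-i}$ for $i\ge c$. By the second inclusion, $\cD_{-c}$ contains $H^1(\cC)$ and surjects onto $H^2(\cC)$. By the first, $1-\varphi$ is bijective on $\cD_c$. This gives
\[
\cD_c\subset(\psi-1)\cD^\Delta,\qquad \cD_c^{\varphi=1}=0,\qquad \cD_c^{\psi=0}\subset(1-\varphi)H^1(\cC).
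\]
So $H^2(\cC)$ and the kernel of $1-\varphi:H^1(\cC)\to\cP$ are finitely generated over $A$ and killed by a power of $Y$. The image is open and bounded in $\cP\cong A((Y))^d$. Hence $\cC$ has finitely generated cohomology and $\cC[1/Y]\cong\cP[-1]$.

As $Y$ is invertible on $\cP$, the map $(1,-\psi)$ identifies $H(\cD)$ with the fibre of $\cC$. The module $\cD^\Delta$ is a direct summand of $\cD$, because $(\Z/p^m)((X))$ contains an element of $\Delta$-trace $1$. So the fibre is a bounded complex of flat $A$-modules. Since $Y$ lies in the radical of $A[[Y]]$, it follows that $\cC$ is perfect.

For a right $A$-module $N$, the module $N\otimes_A\cD$ is the union of the $N'((X))^d$ over the finitely generated $N'\subset N$. Its cokernel in $N((X))^d$ can be computed on series divisible by a high power of $X$. There $\varphi-1$ is bijective. So $N\otimes_AH(\cD)$ is quasi-isomorphic to the Herr complex of $N((X))^d$. Now take $N=\DD'$ and $N=W(k')\otimes\Lambda$, and use \cite{He} in the second case.
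\end{proof}

\subsection{Determinants}\label{def}

On each local factor of $S$, a unit of $S((X))$ is uniquely a product $aX^mu_+u_-$. Here $a\in S^\times$, $u_+\in1+XS[[X]]$, and $u_-$ is a unit in $1+X^{-1}S[X^{-1}]$. Write $a=\ct(u)$. Let $\LL(T)=\LL(D)$ be the $S$-line of degree $d$ generated by symbols $[e]$, one for each basis of $D$, with the relations
\[
[Pe]=\ct(\det P)\,[e].
\]
For $k=\Fp$ the module $\det D$ is generated by the line $(W(\overline{\mathbb F}_p)\otimes\det T)^{\ker\kappa}$. This identifies $\LL(T)$ with the twist of $\det T$ used in \cite{Ve}.

Lemma \ref{tau} turns the trivialisation $\beta_n(e)$ of $\cC[1/Y]$ into an isomorphism
\[
\tau(\cC,\beta_n(e)):\dd_A(H(\cD))^{-1}\to\dd_A(A^d).
\]
It also extends $\ct$ to $K_1(A((X)))$. Let $\Phi$ be the matrix of $\varphi$ on $\cD$ in the basis $e$. We set
\begin{equation}\label{eps}
\epsilon(\cD,e)=s_0^d\cdot\lim_n\ \ct(\Phi)^n\,\tau(\cC,\beta_n(e)),
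\end{equation}
where the constant $s_0\in\Z_p^\times$ is fixed below. Since $\beta_{n+1}(e)=\beta_n(\Phi e)$, Lemmas \ref{basis} and \ref{tau} show that the sequence is eventually constant. They also give $\epsilon(\cD,Pe)=\ct(P)^{-1}\epsilon(\cD,e)$. Hence, for $e$ a basis of $D$,
\[
\epsilon_\Lambda(T):=\epsilon(\cD,e)\cdot[e]:\ \dd_\DD(\RG(K,T))^{-1}\longrightarrow\DD\otimes_S\LL(T)
\]
is independent of $e$.

To fix $s_0$, let $k=\Fp$ and $d=1$, and specialise to $F=1$. Take $e$ in the line above, so that $\beta_n(e)=\Phi^n\beta_0(e)$. After inverting $Y$, the isomorphism of \cite{Ve} for the cyclotomic deformation of $T$ is minus the Coleman map for $\zeta^{-1}$. By \cite[App.~A]{Ve}, that map takes the coordinate of $(1-\varphi)z$ with respect to $(1+X)e$. Fontaine's identification of $D^{\psi=1}$ with Iwasawa cohomology differs from that of Proposition \ref{perfect} by a unit independent of $T$ \cite{CC99}. By Lemma \ref{tau}(b) there is therefore a unique $s_0$ for which \eqref{eps} is the isomorphism of \cite{Ve} for all such $T$. We take this $s_0$.

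\subsection{Twisting}\label{twisting}

\begin{prop}\label{twist}
The isomorphisms $\epsilon_\Lambda(T)$ are multiplicative in exact sequences. They commute with homomorphisms $\Lambda\to\Lambda'$ and with extensions $k'/k$. If $g\in\Gamma$, the map $[e]\mapsto[ge]$ carries the isomorphism defined by $\zeta$ to the one defined by $g\zeta$.
\end{prop}

\begin{proof}
For an exact sequence choose an adapted basis $e$. Then $\beta_n(e)$ is adapted too, and Lemma \ref{tau}(a) applies. Formula \eqref{eps} commutes with base change because $\cC$ does. For $k'/k$ the latter is checked modulo $Y$, by Proposition \ref{perfect}(2). Finally, $g$ transports the whole construction for $X$ to that for $gX$, and it acts on $H(\cD)$ by a map homotopic to the identity.
\end{proof}

For $k=\Fp$ the last assertion says that $\epsilon_\Lambda(T)$ is multiplied by $\det T(g)$, as in \cite{Ve}.

\subsection{The $\epsilon$-formula}\label{formula}

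Let $L/\Q_p$ be finite. From now on $S=K\otimes L$ and $\DD_L=\DD_{\cO_L}[1/p]$. Let $\KK_L$ be the completion of the ring of fractions of $\DD_L$ for the Gauss norm. It is a matrix ring over a skew field. Over these Banach algebras we use the completed group $\widehat K_1$ of Appendix \ref{appB}. No information is lost in passing from $\DD_L$ to $\KK_L$: this is clear for $k=\Fp$, and it is Lemma \ref{K1} for infinite $k$.

Appendix \ref{appA} extends $H$, $\LL$ and $\epsilon$ to $(\varphi,\Gamma)$-modules $D$ over the Robba ring $\cR_S$. By Proposition \ref{compare} this is compatible with $T\mapsto D_{\mathrm{rig}}(T[1/p])$.

Let $M$ be a $(\varphi,N,G_K)$-module with coefficients in $L$, and put $M_{\dR}=(M\otimes\overline K)^{G_K}$. By \cite{Be02,Be08}, the de Rham modules $D$ with $D_{\mathrm{pst}}(D)=M$ correspond to the filtrations of $M_{\dR}$. They all lie in $\NN(M)[1/t]$, where $\NN(M)$ belongs to the trivial filtration. We write $M(\alpha)$ for $M$ with $\varphi$ multiplied by $\alpha$. The formula has four ingredients.

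a) $\Gamma(D)=\prod_j\Gamma^*(j)^{-\operatorname{rk}\mathrm{gr}^{-j}M_{\dR}}\in S^\times$, the ranks being taken on each factor of $S$. Here $\Gamma^*(j)=(j-1)!$ for $j>0$ and $\Gamma^*(j)=(-1)^j/(-j)!$ for $j\le0$.

b) $\mathrm{Eul}(M)=[1-\varphi]\,[1-p^{-1}\varphi^{-1}]^{-1}\in K_1(\KK_L)$, where $\varphi$ acts on $\KK_L\otimes_SM^{G_K}$ as in \eqref{lin}. The two operators are invertible over formal power series in $F^{-1}$ and in $F$ respectively. Hence they are invertible over $\KK_L$.

c) $\theta(D):\dd(H(\KK_L\hot D))^{-1}\to\KK_L\otimes\det M_{\dR}$. By Proposition \ref{BK} the complex has cohomology only in degree $1$, and $\theta(D)$ is the determinant of the exact sequence
\[
0\to\KK_L\otimes(M_{\dR}/\mathrm{Fil}^0)\xrightarrow{\ \exp\ }H^1\xrightarrow{\ \exp^*\ }\KK_L\otimes\mathrm{Fil}^0\to0 .
\]

d) $\epsilon_{\dR}(M):\DD_L\otimes\det M_{\dR}\to\DD_L\otimes\LL(M)$, where $\LL(M):=\LL(\NN(M))$.

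We identify $\LL(M)$ with $\LL(D)$ as follows. Let $h:\operatorname{Spec}S\to\Z$ be the sum of the Hodge--Tate weights, and put
\[
t^h=(-X)^h\prod_{m\ge1}\Bigl(\frac{\varphi^m(X)}{p\,\varphi^{m-1}(X)}\Bigr)^{\sigma^m(h)} .
\]
For constant $h$ this is the usual power of $t$. We have $\det D=t^h\det\NN(M)$, and we use multiplication by $t^h$.

The map $\epsilon_{\dR}(M)$ will be a \emph{monomial} $F^mf$. This means that $m\in\Z$ and that $f:\det M_{\dR}\to\LL(M)$ is an $S$-linear isomorphism, taken modulo $(\sigma-1)S^\times$.

For $k=\Fp$ we take $m=-a(M)$, where $a$ is the Artin conductor. We take for $f$ the comparison isomorphism multiplied by Deligne's constant $\epsilon(M,\psi_\zeta,dx)$, as in \cite[\S3.3]{FK} and \cite[Lemma~3.4]{Na2}. Here $\psi_\zeta(p^{-n})=\zeta_{p^n}$ and $\Z_p$ has volume $1$. The conductor and the constant are those of the Weil representation, with $N$ ignored, as it is in b).

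For infinite $k$ we define $\epsilon_{\dR}$ by the following theorem, which is proved in Section \ref{infinite}. A \emph{model ring} is the perfection $R\subset k$ of a smooth $\Fp$-subalgebra. Representations $\rho$ with finite image are viewed as $(\varphi,N,G_K)$-modules.

\begin{thm}[Geometric $\epsilon$-factors]\label{geom}
There is a unique way to attach monomials $\epsilon_{\dR}(M)$ to all $M$, for all infinite $k$ and all $L$, with the following properties.
\begin{enumerate}
\item $\epsilon_{\dR}$ is multiplicative in exact sequences and commutes with extension of $L$. It turns induction from a finite unramified extension into restriction of scalars.
\item If $\rho$ has finite image and $E$ is an isocrystal over $k$, then
\[
\epsilon_{\dR}(\rho\otimes E)=\epsilon_{\dR}(\rho)^{\operatorname{rk}E}\cdot\det(\varphi_E)^{a(\rho)} .
\]
\item If $\rho$ has finite image, then $\epsilon_{\dR}(\rho)=F^{-a(\rho)}f$. For every $n$ there is a model ring $R$ such that $\rho$, and $f$ up to $1+p^n(W(k)\otimes\cO_L)$, are defined over $W(R)[1/p]$, with the following property. For each closed point $x$ of $R$, the norm of $F^{-a(\rho)}f_x$ from $k(x)$ to $\Fp$ equals $\epsilon_{\dR}(\Ind^{G_{\Q_p}}\rho_x)$ up to $1+p^n\cO_L$.
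\end{enumerate}
\end{thm}

\subsection{The descent}

For a de Rham module $D$ define $\eta(D)$ over $\KK_L$ by
\[
\epsilon(D)=\Gamma(D)\cdot\mathrm{Eul}(M)\cdot\eta(D)\circ\theta(D),
\]
and put $\eta(M)=\eta(\NN(M))$. The latter is multiplicative in exact sequences, since all other terms are. We have to show that $\eta(D)=\epsilon_{\dR}(M)$. If $M$ is unramified with $N=0$, then $\det M_{\dR}=\LL(M)$, so it makes sense to ask whether $\eta=1$.

For $k=\Fp$ we may also use as coefficient ring the algebra $\cO(J)$ of any closed annulus $J$ in the variable $F$.

\begin{lem}\label{rankone}
For $k=\Fp$ and $D=t^j\cR$ we have $\eta(D)=1$ as a meromorphic function on every $J$. For any $k$ and any unramified $M$ with $N=0$ we have $\eta(M)=1$.
\end{lem}

\begin{proof}
Enlarge $J$ so that it contains the circle $|F|=|p|^j$. On this circle $D$ specialises to the unramified twists of $\Q_p(j)$. There $\eta=1$ by \cite{Ve}, away from the zeros of the Euler factors. This proves the first claim.

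For large $J$ the operator $F^{-1}\otimes\varphi$ makes $\KK_L\otimes M$ a $(\KK_L,\cO(J))$-bimodule. The Euler factors act invertibly on it, and $\KK_L\hot\NN(M)$ is the base change of $\cO(J)\hot\cR$ along it. So the second claim follows from the case $j=0$.
\end{proof}

\begin{prop}\label{modif}
$\eta(D)=\eta(M)$ for every de Rham module $D$.
\end{prop}

\begin{proof}
Any two filtrations are joined by steps $D'\subset D$ which change one $\mathrm{Fil}^i$ by a simple $S$-module $v$. Put $A=\KK_L$ and $Av=A\otimes_Sv$. For such a step, \eqref{torsion} gives
\[
\cD/\cD'\cong Av\hot_{\Q_p}Q_j,\qquad Q_j=t^j\cR_{\Q_p}/t^{j+1}\cR_{\Q_p},\qquad j=-i .
\]
Both $\epsilon(D)/\epsilon(D')$ and $\theta(D)/\theta(D')$ are thus trivialisations of $Av\otimes\dd_{\Q_p}(H(Q_j))$. We claim that each comes from a trivialisation of $\dd_{\Q_p}(H(Q_j))$ which depends only on $j$.

For $\theta$ this is read off from the proof of Proposition \ref{BK}. If $j\ne0$ it is the trivialisation of an acyclic complex. If $j=0$ it is given by the identification $H^0\cong H^1$ used to define $\exp^*$.

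For $\epsilon$ choose bases $e'=Pe$ with $\det P=t^h$, where $h$ is the characteristic function of the support of $v$. On the circles of Appendix \ref{appA}, $t$ is invertible. Since $F$ permutes the idempotents of $S$, the class of $P$ in $K_1$ of such a circle is that of $t$ acting on $Av$. Likewise $\ct(\Phi')/\ct(\Phi)$ is the class of $p$ on $Av$. Now glue the deformation complexes $\cC'\subset\cC$ to the outer disc by the same basis $\beta_n(e')$. The quotient is $Av\otimes\cC(Q_j)$, glued to zero. By Lemmas \ref{basis} and \ref{tau}, the ratio of the $n$-th terms of \eqref{eps} is
\[
Av\otimes\bigl(p^{-n}\,\ct(t)\,\tau(\cC(Q_j))\bigr)
\]
up to a factor tending to $1$. Here $\ct(t)$ is taken on a fixed circle. This proves the claim.

The ratio $\Gamma(D)/\Gamma(D')$ is also a rational number depending only on $j$, acting on $Av$. Hence $\eta(D)/\eta(D')$ is the class of a constant $c_j\in\Q_p^\times$ on $Av$. Lemma \ref{rankone}, applied to $t^{j+1}\cR\subset t^j\cR$, gives $c_j=1$.
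\end{proof}

The equality $\eta(M)=\epsilon_{\dR}(M)$ is Theorem \ref{Fp} for $k=\Fp$. For infinite $k$ it is established in Section \ref{infinite}. Altogether we obtain the following.

\begin{thm}[$\epsilon$-isomorphisms]\label{main}
Let $p$ be any prime, and let $k$ be $\Fp$ or an infinite perfect field of characteristic $p$. For all pairs $(\Lambda,T)$ there are isomorphisms
\[
\epsilon_\Lambda(T):\dd_\DD(\RG(K,T))^{-1}\to\DD\otimes\LL(T)
\]
with the properties of Proposition \ref{twist}. If $\Lambda=\cO_L$ and $V=T[1/p]$ is de Rham with $M=D_{\mathrm{pst}}(V)$, then over $\KK_L$
\[
\epsilon_{\Lambda}(T)=\Gamma(V)\cdot\mathrm{Eul}(M)\cdot\epsilon_{\dR}(M)\circ\theta(V).
\]
For $k=\Fp$ and $T$ of rank one, the specialisation $F=1$ is the isomorphism of \cite{Ve}.
\end{thm}

\section{Finite residue fields}\label{finite}

\begin{thm}\label{Fp}
For $k=\Fp$ we have $\eta(M)=\epsilon_{\dR}(M)$.
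\end{thm}

\begin{proof}
Put $c(M)=\eta(M)/\epsilon_{\dR}(M)$. It is multiplicative, and we may enlarge $L$. Every irreducible $M$ is then of the form $\rho(\alpha)$ with $\rho$ of finite image, and $c(\rho(\alpha))(F)=c(\rho)(F/\alpha)$. The unramified part of $\rho$ contributes $1$, by Lemma \ref{rankone}. For the remaining part, Proposition \ref{BK} shows that $c$ is a unit on every annulus. So $c(\rho)$ is a constant times a power of $F$.

By Brauer induction in degree zero \cite{De} it suffices to prove the following. For every finite extension $K'/\Q_p$, the function $c(\Ind\,\chi^{-1})=c_\chi F^{m_\chi}$ is a constant independent of the character $\chi$ of finite order. Fix a uniformiser $\pi$ of $K'$, and let $q$ be the order of its residue field. Uniformisers correspond to geometric Frobenius elements. After an unramified twist we may assume $\chi(\pi)=1$.

\emph{Step 1: Lubin--Tate theory.} Take a Lubin--Tate group for $\pi$, with logarithm $\lambda$ and invariant derivation $\partial$. Let $\xi=(\xi_m)$ generate its Tate module, with period $t_\pi\in B_{\dR}$. Let $f=\exp(\Omega\lambda)$ generate the homomorphisms to $\widehat{\mathbb G}_m$ over $\cO_{\mathbb C_p}$. With $\psi'=\psi_\zeta\circ\mathrm{Tr}$ we have $f([x]\xi_m)=\psi'(bx/\pi^m)$ for a generator $b$ of the inverse different. Let $u$ be a norm-compatible system of units, with Coleman power series $g$. We use three known facts.
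\begin{itemize}
\item There is a locally $K'$-analytic distribution $\mu$ on $\cO_{K'}$ such that $(\partial^r\log g)(z)=\Omega^{r-1}\int x^{r-1}f([x]z)\,d\mu$ for all $r\ge1$ \cite{ST}.
\item For $m,r\ge1$, the dual exponential of the twist of $u$ by $\xi^{-r}$, over $K'(\xi_m)$, is
\[
\pm\frac{\pi^{-mr}}{(r-1)!}\,(\partial^r\log g)(\xi_m)\cdot t_\pi^rt^{-1}\otimes(\xi^{-r}\otimes\zeta),
\]
with a fixed sign \cite[Ch.~II, Thm.~2.1.7]{Ka1}.
\item $\Omega t_\pi\equiv bt$ modulo $\mathrm{Fil}^2$. Indeed, the Weil pairing of $x\xi$ and $f$ is $\mathrm{Tr}(bx)\zeta$, and it is compatible with the Hodge--Tate decomposition \cite[\S5]{Fo}. Compare the parts which are $K'$-linear in $x$.
\end{itemize}

\emph{Step 2: two analytic functions.} Let $\mathfrak X$ be the curve of locally $K'$-analytic characters $\delta$ of $\cO_{K'}^\times$, extended by $\delta(\pi)=1$. Its geometric components correspond to the characters of the group of roots of unity $\mu(K')$. Indeed, $\log$ embeds $\cO_{K'}^\times/\mu(K')$ with finite index into some $\pi^{-i}\cO_{K'}$, whose character variety is a disc over $\mathbb C_p$ \cite{ST}. The function
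\[
\mathcal A(\delta)=\int_{\cO_{K'}^\times}\delta(x)x^{-1}d\mu
\]
is analytic on $\mathfrak X_{\mathbb C_p}$.

Put $V_\delta=\delta^{-1}(1)$, and remove from $\mathfrak X$ the finitely many points where $H^0$ or $H^2$ of $V_\delta$ is nonzero. The groups $H^1(K',V_\delta)$ then form a vector bundle of rank $[K':\Q_p]$, in which $u$ defines a section $z$. At an embedding $\iota\ne\mathrm{id}$ of $K'$ the Sen weight of $\delta$ vanishes identically. By Sen theory in families \cite{BC}, $D_\iota=(\mathbb C_p\hot_{K',\iota}\delta)^{G_{K'}}$ is a line bundle generating $\mathbb C_p\hot\delta$. Moreover $H^1(K',\mathbb C_p\hot_{K',\iota}\delta)=D_\iota\cdot\log\kappa$. The map $H^1(K',\delta)\to D_\iota$ has a Tate dual $E_\iota:D_\iota^\vee\to H^1(K',V_\delta)$.

Choose local generators $d_\iota$ of $D_\iota^\vee$. Take the $\epsilon$-isomorphism of the family $\Ind\,V_\delta$ over $\cO_L[[\cO_{K'}^\times]]$, at $F=1$, and apply it to
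\[
z\wedge\textstyle\bigwedge_{\iota\neq\mathrm{id}}E_\iota(d_\iota).
\]
Express the result in the standard basis of $\mathbb C_p\hot\det\Ind\,V_\delta$ and divide by the periods of the $d_\iota$. This gives an analytic function $\mathcal B(\delta)$, independent of the $d_\iota$.

\emph{Step 3: their values.} Let $\delta(x)=\chi(x)x^r$ on units, with $r$ large. The $E_\iota$ then make up the Bloch--Kato exponential of $V_\delta$, and $\mathrm{Fil}^0$ is the line at $\iota=\mathrm{id}$. The Weil character of $V_\delta$ is $\omega(x)=\delta(x)^{-1}x^r|x|$, with $\omega(\pi)=\pi^r/q$. So $D_{\mathrm{pst}}(\Ind\,V_\delta)=(\Ind\,\chi^{-1})(\alpha_r)$, where $\alpha_r^{\log_pq}=\pi^r/q$. No Euler factor vanishes at $F=1$. By Proposition \ref{modif}, $\mathcal B(\delta)$ is $c_\chi\alpha_r^{-m_\chi}$ times the product of the $\Gamma$-factor, the Euler factor, the $\epsilon$-factor and the period of $\exp^*(z)$.

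Suppose that $\chi$ has conductor $m\ge1$, and put $G(\chi)=\sum_a\chi(a)\psi'(ba/\pi^m)$. The Euler factor is $1$. Up to constants independent of $\chi$ and $r$, the other three factors are
\[
(-1)^{r}(r-1)!,\qquad \delta(b)b^{-r}\pi^{rm}q^{-m}G(\chi),\qquad
\frac{\pi^{-mr}}{(r-1)!}\Bigl(\frac{\Omega t_\pi}{t}\Bigr)^{r}G(\chi^{-1})\,\mathcal A(\delta).
\]
The second is Tate's formula for $\epsilon(\omega,\psi')$, combined with inductivity in degree zero. The third follows from Step 1, because
\[
\textstyle\sum_a\chi^{-1}(a)(\partial^r\log g)([a]\xi_m)=\Omega^{r-1}G(\chi^{-1})\mathcal A(\delta).
\]
Since $G(\chi)G(\chi^{-1})=\chi(-1)q^m$, we get
\begin{equation}\label{AB}
\mathcal B(\delta)=C\cdot c_\chi\alpha_r^{-m_\chi}\cdot\delta(-b)\,\mathcal A(\delta)
\end{equation}
with $C\ne0$ independent of $\chi$ and $r$.

For $\chi=1$ put $w=(\partial^r\log g)(0)$. The norm relation for $g$ says that the values of $\partial^r\log g$ at the $\pi$-torsion points add up to $\pi^rw$. So the coefficient of $\exp^*(z)$ is $\pm(1-\pi^{-r})w/(r-1)!$, and $\Omega^{r-1}\mathcal A(\delta)=(1-\pi^r/q)w$. The Euler factor is $(1-\pi^r/q)/(1-\pi^{-r})$. Hence \eqref{AB} holds in this case too.

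\emph{Step 4: conclusion.} Consider the component of the trivial character. For each $\chi$ it contains $\chi x^r$ for all $r$ in one residue class modulo $\#\mu(K')$. At such a point the classes $z$ span $H^1$ as $u$ varies, and $\exp^*\neq0$. So we can choose $u$ such that $\mathcal A$ is not identically zero on this component. The function $\mathcal B/(C\delta(-b)\mathcal A)$ is then meromorphic there. It takes the value $c_\chi\alpha_r^{-m_\chi}$ at $\chi x^r$ for almost all such $r$.

Let $r$ tend to infinity while converging $p$-adically to one of these values. Continuity forces $m_\chi=0$. The points $\chi x^r$ accumulate, so the function is the constant $c_\chi$. Hence $c_\chi$ does not depend on $\chi$.
\end{proof}

\section{Infinite residue fields}\label{infinite}

We prove Theorem \ref{geom} and show at the same time that $\epsilon_{\dR}=\eta$.

\subsection{Uniqueness}\label{unique}

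Suppose that $f$ and $f'$ both satisfy (3). Their ratio $a\in S^\times$ is, up to $1+p^n(W(k)\otimes\cO_L)$, a unit over a model ring $R$. Its norms at all closed points lie in $1+p^n\cO_L$. The isocrystal defined by $a$ thus has slope zero. Modulo $p^n$ it corresponds to a character $\pi_1(R)\to(\cO_L/p^n)^\times$ which is trivial on all Frobenius elements. By Chebotarev's theorem this character is trivial. As $n$ is arbitrary, $a\in(\sigma-1)S^\times$.

It remains to reduce a general $M$ to modules $\rho\otimes E$. We may assume $N=0$. We may also enlarge $L$, since this does not identify distinct isocrystals. Then $M$ is a module for a finite Galois group $G$. By Solomon's induction theorem it is a virtual sum of modules induced from hyperelementary subgroups. These are supersolvable.

Suppose that the inertia subgroup of such a group does not act by scalars on an irreducible module. Then its image contains a normal subgroup which is cyclic and nontrivial modulo the scalars, hence abelian. The eigenspaces of this subgroup show that the module is induced from a smaller group. So we arrive at modules over finite extensions $K'$ on which inertia acts by a character $\chi$, invariant under $G_{K'}$. As $G_{K'}\to G_{k'}$ splits, $\chi$ extends to a character of $G_{K'}$ of finite order. The module is then $\chi\otimes E$ for an isocrystal $E$ over $k'$. Its induction to $W(k')[1/p]$ has the form $\rho\otimes E$. Now (1) and (2) determine $\epsilon_{\dR}(M)$.

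\subsection{Existence}

The constructions of Appendix \ref{appA} commute with base change along bimodules. This includes extension of $L$ and restriction of scalars, so $\eta$ satisfies (1).

To see that $\eta(M)$ is a monomial, assume $N=0$ and split off the inertia invariants. These contribute $1$, by Lemma \ref{rankone}. For the complement, $\eta$ is defined over $\DD_L$ by Proposition \ref{BK}, and Lemma \ref{K1} applies. In (2) and (3) we may likewise assume that $\rho$ has no inertia invariants.

\emph{Spreading out.} The field $K$ is the completed union of the rings $W(R)[1/p]$. By Krasner's lemma the extension cut out by $\rho$ comes from a finite \'etale Galois algebra over $W(R)[1/p]$ for some model ring $R$. After enlarging $R$ it is given by an Eisenstein polynomial over a finite \'etale $W(R)$-algebra, and the differences of its roots are units times powers of a root. Then $a(\rho_x)=a(\rho)$ for all $x$.

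By tilting \cite[Thm.~3.6.21]{KL}, the algebra gives a $\Gamma$-equivariant Galois algebra over $R((X))$. This lifts uniquely to the ring of overconvergent Laurent series over $W(R)$, which is henselian along $p$. Taking the $\rho$-part, we get a $(\varphi,\Gamma)$-module $D_R$, which is free after enlarging $R$. It specialises to $D_{\mathrm{rig}}(\rho)$ and to all $D_{\mathrm{rig}}(\rho_x)$. At a zero of $t$ of large level $m$, the group $\Gamma$ acts on the fibre of $D_R$ through $G(\Q_p(\mu_{p^m})/\Q_p)$, because it does so over $k$. Its invariants provide a module $M_{\dR}$ and a map $\exp^*$ over $R$, both compatible with base change.

Fix $\alpha\in L^\times$ and multiply $\varphi$ by $\alpha$. We apply Appendix \ref{appA} to the Banach algebra
\[
A_R=(W(R)\otimes L)\langle F^{\pm1}\rangle\subset\DD_L .
\]
The union of the $A_R$ is dense in $\DD_L$. The cone of $\exp^*$ is perfect over $A_R$ and becomes acyclic over $\DD_L$. Approximating a contracting homotopy, we see that it is acyclic after enlarging $R$. So $\eta(\rho(\alpha))$ is defined over $A_R$, compatibly with specialisation.

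Over $\DD_L$ it is a monomial $F^mf$. Modulo $U_n$ (Appendix \ref{appB}) this equality is expressed by finitely many elementary matrices. Approximating them and $f$, we see that it holds modulo $U_n$ over $A_R$ for a larger $R$.

\emph{Specialisation.} Now specialise to a closed point $x$ and restrict scalars to $\Fp$. Theorem \ref{Fp} shows that the norm of $F^mf_x$ is congruent to
\[
\epsilon_{\dR}\bigl((\Ind\,\rho_x)(\alpha)\bigr)=\alpha^{[k(x):\Fp]\,a(\rho)}\,\epsilon_{\dR}(\Ind\,\rho_x).
\]
Hence $m=-a(\rho)$, and the case $\alpha=1$ is (3). By the first paragraph of \S\ref{unique} we also get $\eta(\rho(\alpha))=\alpha^{a(\rho)}\eta(\rho)$.

For (2) we use the slope decomposition and enlarge $L$. So we may assume $E=E_0(\alpha)$ with $E_0$ of slope zero. Then $\DD_L\otimes_SE_0$ is a $\DD_L$-bimodule, with $F^{-1}$ acting on the right by $F^{-1}\otimes\varphi$. Base change along it replaces $\rho(\alpha)$ by $\rho\otimes E$. It sends $F^{-1}$ to $F^{-\operatorname{rk}E}\det(\varphi_{E_0})$ and $f$ to $f^{\operatorname{rk}E}$. This gives (2), and completes the proofs of Theorems \ref{geom} and \ref{main}. \qed

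\appendix

\section{$p$-adic Hodge theory and $(\varphi,\Gamma)$-modules}\label{appA}

Let $A$ be a Banach $\Q_p$-algebra, not necessarily commutative or noetherian. For an integer $a\ge0$, \emph{circle $a$} is given by $v_p(X)=p^{-a}/(p+1)$, and $|\cdot|_a$ is its Gauss norm. These circles contain no zero of $t$. Between two consecutive ones the zeros of $t$ have exactly one level $m$, that is, $1+X$ is a primitive $p^m$-th root of unity. Let $A_{[a,b]}$ be the ring of Laurent series over $A$ converging between circles $a$ and $b$.

A $(\varphi,\Gamma)$-module $\cD$ is a finite free module over some $A_{[a_0,\infty)}$. It carries a continuous action of $\Gamma$ and a commuting operator $\varphi:\cD_I\to\cD_{I+1}$ with invertible matrix, all of them $A$-linear. For $D$ over $\cR_S$, formula \eqref{lin} defines such a module $A\hot D$ over each of the algebras $A$ used above. We define $\LL(D)$ as in \S\ref{def}.

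On each circle $\gamma_n$ tends to $1$ in operator norm. So Lemma \ref{basis} holds with the same proof, applied to the two boundary norms of a fixed interval $I$. It says that $\cP_{I+n}=(\cD_{I+n}^{\psi=0})^\Delta$ has the basis $\beta_n(e)$ over $B_{I+n}$. Here $B_I$ denotes the ring $A_{I-n_0}$ in the variable $Y$.

Let $H_{[a,b]}$ be the Herr complex formed with $\varphi-1:\cD_{[a,b]}\to\cD_{[a+1,b]}$. Given $n$, let $B^+$ be the ring of the closed disc bounded by the outer circle of $B_{[n,n+1]}$. Let $\cC$ be the Herr complex of $\cD\hot B^+$, with $\gamma-(1+Y)$ in place of $\gamma-1$.

\begin{prop}\label{banach}
\begin{enumerate}
\item For $b>a\gg0$ the complexes $H_{[a,b]}$ are perfect, commute with base change, and are quasi-isomorphic under restriction. We call them $H(\cD)$.
\item For $a>n\gg0$, apply $(1-\varphi\psi)\psi^{a-n}$ to the degree one component $\cD^\Delta_{[a,a+1]}$. This induces an isomorphism $\cC\otimes B_{[n,n+1]}\cong\cP_{[n,n+1]}[-1]$. These isomorphisms agree on common circles.
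\end{enumerate}
\end{prop}

\begin{proof}
(1) On $\cD_{[a,b]}/\cD_{[a,b+1]}\to\cD_{[a+1,b]}/\cD_{[a+1,b+1]}$ the restriction is bijective and $\varphi$ is zero. So $b$ is irrelevant. On $\cD_{[a+1,b]}/\cD_{[a,b]}\to\cD_{[a+2,b]}/\cD_{[a+1,b]}$ the restriction is zero and $\varphi$ is injective. Its cokernel is a quotient of two modules $\cD_I^{\psi=0}$, on which $\gamma-1$ is invertible. So $a$ is irrelevant.

The quasi-isomorphism $H_{[a,a+3]}\to H_{[a+1,a+2]}$ is completely continuous. It is a homotopy equivalence by the open mapping theorem. By Lemma \ref{CS} the complexes are homotopy equivalent to complexes of finite projective modules. This also gives base change.

(2) Fix a large $a_1$ and decompose
\[
\cD_{[a,a+1]}=\varphi^{a-a_1}\cD_{[a_1,a_1+1]}\oplus\bigoplus_{a_1<m\le a}\varphi^{a-m}\cD^{\psi=0}_{[m,m+1]},
\]
and similarly $\cD_{[a+1,a+1]}$. Work over $I=[n,n+1]$ with $n$ large. On the first summand $\gamma-(1+Y)$ is invertible: for a fixed large $i$ the operator $\gamma^{p^i}-1$ is small, whereas $|(1+Y)^{p^i}-1|$ is close to $1$. On $\cP_{I'}\hot B_I$ it is the difference of the two coordinates on a product of annuli. So it is injective with cokernel $\cP_{I'\cap I}$. What remains of $\varphi-1$ is the \v Cech complex of $\cP_I$ for the covering by the intervals $[m,m+1]$.
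\end{proof}

We now define $\epsilon(\cD,e)$ by \eqref{eps}, gluing along circle $a_0+n$. By Lemma \ref{tau}(a) we may equally use circle $a_0+n+1$. There $\beta_{n+1}(e)=\beta_n(\Phi e)$. So the ratios of consecutive terms tend to $1$, and the limit exists with respect to $\widehat K_1(A)$. As before it is multiplicative, and $\epsilon(\cD,Pe)=\ct(P)^{-1}\epsilon(\cD,e)$. It commutes with base change along Banach bimodules which are finite free on the left.

\begin{prop}\label{compare}
For $\Lambda=\cO_L$ we have $\RG(K,T)[1/p]\cong H(\DD_L\hot D_{\mathrm{rig}}(T[1/p]))$, compatibly with the two definitions of $\epsilon$.
\end{prop}

\begin{proof}
Put $A^\circ=\DD_{\cO_L}$ and $A=\DD_L$. Choose an overconvergent basis $e$ of $D(T)$ \cite{CC98}. Let $\widehat\cD$ be the limit of the modules \eqref{lin}, with $p$ inverted. Let $\cD_{[a,\infty]}\subset\widehat\cD$ be the Banach space of sections over $[a,\infty)$ with bounded coefficients.

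There is $c$ with $|\Phi^{\pm1}|_s\le|X|_s^{-c}$ for all $s\ge a$. Hence, for large $N$, $\varphi$ contracts every $|\cdot|_s$ on series involving only the $X^i$ with $i\ge N$. Likewise $\psi$ contracts $|\cdot|_a$ on series involving only $i\le-N$, and it lowers their pole order modulo $p$. Neither operator increases the $p$-adic norm. Truncate them to these ranges of $i$ and sum the geometric series, as in \cite{CC99} and \cite[Prop.~1.2.6]{Ke}. This gives bijections
\[
\psi-1\text{ on }\widehat\cD/\cD_{[a,\infty]},\qquad
\varphi-1:\cD_{[a,\infty)}/\cD_{[a,\infty]}\to\cD_{[a+1,\infty)}/\cD_{[a+1,\infty]} .
\]
For large $n$, convexity gives $|(\gamma_n-1)x|_s\le|X|_s^2|x|_s$ for all $s\ge a$. So $\beta_n(e)$ is also a basis of $\cP_{[a+n,\infty]}$ over the ring $B_{[a+n,\infty]}$ of bounded series.

Let $C$ be a bounded complex of finite projective $A^\circ[[Y]]$-modules representing the limit of the complexes of Proposition \ref{perfect}. By the first bijection, $C[1/p]$ maps quasi-isomorphically to the $\psi$-complex of $\cD_{[a,\infty]}^\Delta$. Take the completed tensor product over $\Q_p$ with the ring of a closed disc, which is exact, and then the cone of $\gamma-(1+Y)$. From $C$ we get $C\otimes B^+$. For large $a$ the operator $\gamma-(1+Y)$ is invertible on $\cP_{[a,\infty]}$. So from the $\psi$-complex we get the Herr complex, which is $\cC$ by the second bijection. Thus $C\otimes B^+\cong\cC$, compatibly with the maps to $\cP[-1]$.

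The map $C\to\cP[-1]$ is defined over $B_{[s,\infty]}$ and is a quasi-isomorphism over the $p$-adic completion of $A^\circ((Y))$. Approximating a homotopy, we see that it is one over $B_{[s,\infty]}$ for large $s$. By Lemma \ref{tau}(a), the $n$-th terms of the two sequences \eqref{eps} agree for large $n$.
\end{proof}

Now let $D$ be de Rham. Let $\iota_m$ be Berger's localisation map at the level $m$ lying in $[a,a+1]$. For de Rham modules $D'\subset D$ with the same $M$, the rule $u\otimes x\mapsto uF^m\otimes\iota_m(x)$ gives
\begin{equation}\label{torsion}
(\cD/\cD')_{[a,a+1]}\cong A\otimes_S\bigl(D^+_{\mathrm{dif},m}(D)/D^+_{\mathrm{dif},m}(D')\bigr),
\end{equation}
while $\cD/\cD'$ vanishes on circle $a+1$. Hence $H^0(\cD/\cD')=A\otimes(\mathrm{Fil}^0D/\mathrm{Fil}^0D')$, and cup product with $\log\kappa$ identifies it with $H^1$. For large $i$, we define $\exp$ as the connecting map of $D\subset t^{-i}\NN(M)$, and $\exp^*$ by the projection to $D/t^i\NN(M)$. We choose their signs so that for $k=\Fp$ they specialise to the maps of Bloch and Kato used in \cite{Ve}; see \cite{Na1,IN}.

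\begin{prop}\label{BK}
Filter $M$ by the kernels of the powers of $N$. Assume that $1-\varphi$ and $1-p\varphi$ are invertible on $A\otimes(\mathrm{gr}\,M)^{G_K}$. Then $H(\cD)$ has cohomology only in degree $1$, and the following sequence is exact:
\[
0\to A\otimes(M_{\dR}/\mathrm{Fil}^0)\xrightarrow{\ \exp\ }H^1(\cD)\xrightarrow{\ \exp^*\ }A\otimes\mathrm{Fil}^0\to0 .
\]
\end{prop}

\begin{proof}
First let $D=\NN(M)$. By d\'evissage we may assume $N=0$. By Proposition \ref{banach} we may compute over the full Robba ring. Then $D$ is a direct summand of a constant differential module on a finite \'etale cover, whose ring is again a Robba ring \cite{Be08}. Termwise integration shows that
\[
\nabla=\log\gamma/\log\kappa(\gamma):\cD\to t\cD
\]
has finite projective kernel and cokernel, on which $\Gamma$ acts through a finite quotient. Their $\Gamma$-invariants are $A\otimes M^{G_K}$, with Frobenius $\varphi$ and $p\varphi$ respectively. So $\nabla$ induces $H(\cD)\cong H(t\cD)$.

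As an endomorphism of $\cD$, the operator $\nabla$ is divisible by $\gamma-1$. Hence the inclusion $t\cD\subset\cD$ is zero on cohomology. This gives exact sequences
\[
0\to H^i(\cD)\to H^i(\cD/t\cD)\to H^{i+1}(\cD)\to0 .
\]
Taking $i=-1,2,1$ proves the claim for $\NN(M)$. The claim for $t^{-i}\NN(M)$ with $i\ge0$ follows, as the quotient is acyclic.

Every $D$ is reached from some $t^{-i}\NN(M)$ by simple steps $D'\subset D$. If $\mathrm{Fil}^0$ does not change, neither do the cohomology and the two maps. Otherwise put $v=\mathrm{Fil}^0D/\mathrm{Fil}^0D'$. The claim for $D$ shows that $H^0(\cD')=H^2(\cD')=0$ and that
\[
0\to A\otimes v\xrightarrow{\ \exp\ }H^1(\cD')\to H^1(\cD)\xrightarrow{\ \exp^*\ }A\otimes v\to0
\]
is exact. The claim for $D'$ follows.
\end{proof}

\section{Determinant functors}\label{appB}

We use the determinant functors $\dd_A$ of \cite{FK}, as recalled in \cite[App.~B]{Ve}. Isomorphisms between two objects form a torsor under $K_1(A)$. For a Banach algebra $A$ let $U_n\subset K_1(A)$ be the image of the matrices $g$ with $\|g-1\|\le|p|^n$. We put $\widehat K_1(A)=\varprojlim K_1(A)/U_n$ and complete the torsors accordingly.

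A map of Banach modules is \emph{completely continuous} if it is a limit of maps factoring through finite free modules. The next lemma is a form of the Cartan--Serre argument, which was applied to $(\varphi,\Gamma)$-cohomology in \cite{KL2}.

\begin{lem}\label{CS}
Let $C$ be a bounded complex of direct summands of $c_0(A)$ which is contractible modulo completely continuous maps. Then $C$ is homotopy equivalent to a bounded complex of finite projective modules.
\end{lem}

\begin{proof}
In the top degree write $1=dh+f+v$, where $f$ factors through $A^m$ and $\|v\|<1$. Then $C^{n-1}\oplus A^m\to C^n$ is a split surjection. So the cone of $A^m[-n]\to C$ is homotopy equivalent to a shorter complex satisfying the hypothesis. A single module with completely continuous identity is finite projective, by the same argument.
\end{proof}

For a Banach algebra $A$ and a circle, let $B$, $B^+$ and $B^-$ be the rings of the circle, of the closed inner disc and of the closed outer disc. For noetherian $A$ killed by a power of $p$, let them be $A((Y))$, $A[[Y]]$ and $A[Y^{-1}]$. We regard the $p$-adic limit of the latter case as the circle of radius $1$.

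Let $\cC$ be perfect over $B^+$, and let $\beta$ be a basis identifying $\cC\otimes B$ with $B^d[-1]$. Gluing $\cC$ to $(B^-)^d[-1]$ gives a complex $\cE$ on the projective line. Its \v Cech complex $R\Gamma(\cE)$ is perfect over $A$. In the noetherian case this follows from formal gluing. In the Banach case it follows from Lemma \ref{CS}, because multiplication by an element of $B$ respects $B=B^+\oplus Y^{-1}B^-$ modulo completely continuous maps.

The two maps $-Y$ and $1$ from $\cE(-1)$ to $\cE$ have as cones the fibres at $0$ and at $\infty$. We obtain
\[
\tau(\cC,\beta):\ \dd_A(\cC|_{Y=0})^{-1}\cong\dd_A(R\Gamma(\cE(-1)))\,\dd_A(R\Gamma(\cE))^{-1}\cong\dd_A(A^d).
\]

\begin{lem}\label{tau}
\begin{enumerate}
\item[(a)] $\tau$ is multiplicative in exact sequences and commutes with base change. It does not change when the circle is moved through an annulus on which $\beta$ is a basis. This includes moving to radius $1$ through bounded series.
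\item[(b)] There is a homomorphism $\ct$ from $K_1(B)$ to $K_1(A)$, or to $\widehat K_1(A)$ in the Banach case, with $\tau(\cC,g\beta)=\ct(g)^{-1}\tau(\cC,\beta)$. It is evaluation at $0$ on $GL(B^+)$ and at $\infty$ on $GL(B^-)$, and $\ct(Y)=1$. If $\cC$ consists of free modules and the determinant of $\beta$ extends to a trivialisation over $B^+$, then $\tau$ is the value of that trivialisation at $0$.
\item[(c)] $\ct(g)\to1$ as $\|g-1\|\to0$, uniformly in the circle. Moreover $\ct(g((1+Y)^p-1))=\ct(g)$ on the circles used above.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The \v Cech complexes are exact in $(\cC,\beta)$ and commute with base change. Those formed with an annulus and with either boundary circle are quasi-isomorphic, by the Laurent decomposition.

(b) The formula is clear for $g\in GL(B^-)$. For $g=\mathrm{diag}(Y,1,\dots,1)$ the two glued complexes differ by a skyscraper at $\infty$. So $\tau$ changes as it does between $\cO$ and $\cO(1)$. Since $(-Y)\wedge1=1\wedge Y$, it does not change at all. Conjugating constant matrices by such $g$, we see that elementary matrices with Laurent polynomial entries do not change $\tau$.

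The same then holds for all elementary matrices, by continuity. In the noetherian case, a matrix close enough to $1$ comes from an automorphism of $\cC$ which is trivial at $0$. In the Banach case, apply the construction over the algebra of convergent sequences in $A$. An element of its $K_1$ is represented by a convergent sequence of matrices.

By Whitehead's lemma, $g\oplus1$ and $1\oplus g$ therefore have the same effect on $\cC\oplus(B^+)^d[-1]$. Hence $\tau(\cC,g\beta)/\tau(\cC,\beta)$ is independent of $(\cC,\beta)$, and this defines $\ct$. For the last assertion, add contractible complexes until $\beta$ is an isomorphism of complexes, and filter by degree.

(c) A matrix $g$ close to $1$ factors as $g_-g_+$ with $g_\pm\in GL(B^\pm)$ and $\|g_\pm-1\|\le\|g-1\|$. This proves the first claim.

For the second, push forward along $Z=(1+Y)^p-1$, using the basis $1,Y,\dots,Y^{p-1}$. The two maps $\cO(-1)\to\cO$ become maps $\cO(-1)^p\to\cO\oplus\cO(-1)^{p-1}$. The map $1$ is diagonal. The map $-Y$ is $\mathrm{diag}(-Z,1,\dots,1)$ times a matrix in $SL_p(\Z)$. Now use the projection formula.
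\end{proof}

\begin{lem}\label{K1}
For infinite $k$ we have $\widehat K_1(\DD_L)=F^\Z\times S^\times/(\sigma-1)S^\times$, and this group injects into $\widehat K_1(\KK_L)$. The second factor is the group of isocrystals of rank one over $k$ with coefficients in $L$.
\end{lem}

\begin{proof}
The factors of $S$ are permuted cyclically by $\sigma$. By Morita equivalence we may assume that $S$ is a field, after replacing $F$ and $\sigma$ by powers. Let $\varpi$ be a uniformiser of $L$. Weierstrass division makes $\DD_L$ Euclidean. So its $K_1$ is generated by the units $aF^m(1+x)$ with $|x|<1$.

Given $i\neq0$, choose $w\in W(k)^\times$ with $\sigma^i(w)\not\equiv w$ modulo $p$; this is possible as $k$ is infinite. The commutator of $w$ and $1+yF^i$ is $1+(w/\sigma^i(w)-1)yF^i$ up to terms of norm at most $|y|^2$. By successive approximation, $F$ and $S^\times$ generate each $K_1/U_n$. The subgroup $(\sigma-1)S^\times$ consists of commutators with $F$.

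We show that there are no further relations, even over $\KK_L$. Put $S_n=\cO_S/p^n$. An element $u\in\KK_L$ of norm $1$ acts on $S_n((F))$ by right multiplication. Let $\ell(u)$ be the graded relative determinant of the lattices $\Sigma=S_n[[F]]$ and $\Sigma u$. Left multiplication by $F$, together with the bases $1$ of $\Sigma/F\Sigma$ and $u$ of $\Sigma u/F\Sigma u$, gives an isomorphism $\sigma^*\ell(u)\cong\ell(u)$.

The class of this graded line with Frobenius is multiplicative in $u$ and trivial on $1+p^n\cO_{\KK_L}$. For $u=F$ its degree is $\pm1$. For $u=a\in\cO_S^\times$ it is the trivial line with Frobenius $a^{\pm1}$. Together with the $\varpi$-adic valuation, this detects $F^\Z\times S^\times/(\sigma-1)S^\times(1+p^n\cO_S)$. Passing to the limit proves the lemma, as the groups $(S_n^\times)^{\sigma=1}$ are finite.
\end{proof}

\end{document}
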